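\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eword}{\epsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\MIX}{\mathrm{MIX}}
\newcommand{\Adh}[1]{\mathsf{Adh}(#1)}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title[Adherences of indexed languages]{Adherences of indexed languages:\\
MIX and the word problem of $\Z^2$ are not indexed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the word problem of $\Z^2$ is not an indexed language.
  This confirms Marsh's conjecture from 1985 that MIX, the set of words
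  with equally many $a$'s, $b$'s and $c$'s, is not indexed. The proof
  uses adherences, in which limits of words certify
  inseparability.
  Our limits are closed polygons in the plane. The main technical result
  is that an indexed language of closed lattice walks has a nowhere dense
  adherence. It follows that no group containing $\Z^2$ has an indexed
  word problem, that MIX is not a well-nested multiple context-free
  language, and that the shuffle of two Dyck languages is not indexed.
\end{abstract}

\maketitle

\section{Introduction}
Indexed grammars~\cite{Aho1968} extend context-free grammars by giving
each nonterminal a stack, which is copied whenever the derivation
branches. Showing that a language is \emph{not} indexed is often hard.
The classical tools are pumping~\cite{Hayashi1973},
shrinking~\cite{Gilman1996} and copying
theorems~\cite{EngelfrietSkyum1976}. They work best on languages that are
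sparse or rigid. Here we treat a language that is neither: the set $O_2$
of closed walks in the square lattice. The question of whether it is
indexed has been raised in two fields.

\subsection*{The language MIX} In mathematical linguistics, the language
\[ \MIX=\{w\in\{a,b,c\}^* \mid |w|_a=|w|_b=|w|_c\} \]
is the standard model of completely free word order. It is rationally
equivalent to $O_2$. Marsh~\cite{Marsh1985} conjectured that MIX is not
indexed (see also~\cite{Gazdar1988}). Kanazawa and
Salvati~\cite{KanazawaSalvati2012} proved that it is not a tree-adjoining
language. This settles the case of \emph{linear} indexed grammars, which
pass the stack to only one child. Their result leaves open even the
intermediate class of well-nested multiple context-free languages. In the
other direction, Salvati~\cite{Salvati2015} used the topology of plane
curves to show that MIX and $O_2$ are multiple context-free.

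\subsection*{Word problems} In group theory, $O_2$ is the word problem of
$\Z^2$. A finitely generated group has a context-free word problem exactly
when it is virtually free~\cite{MullerSchupp1983,Dunwoody1985}. It is a
long-standing question whether indexed grammars yield any further groups,
and $\Z^2$ is the basic test case. Gilman and
Shapiro~\cite{GilmanShapiro1998} showed that no further accessible groups
arise from deterministic nested stack automata with limited erasing. The
question has also been posed for the subclasses of ET0L and EDT0L
languages~\cite{CiobanuElderFerov2018}, and Bishop, Elder, Evetts, Gallot
and Levine~\cite{BishopEtAl2025} proved that the word problem of $\Z$ is
not EDT0L. As far as we know, the case of $\Z^2$ has remained open for
indexed grammars.

\subsection*{Contribution} We show that $O_2$ and MIX are not indexed. We
make no assumption on determinism, erasing or copying.

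Our approach has an analogue in Zetzsche's work on separability by piecewise
testable languages~\cite{Zetzsche2018}, which builds on the adherences
of~\cite{LerouxSchmitz2015,GoubaultLarrecqSchmitz2016}. There, the absence
of a separator is certified by a limit of words, namely an ideal of a
well-quasi-ordering. This limit is described by a loop pattern and
approximated by witness words. To handle modular predicates, Zetzsche
replaces the limit step by step with one whose witnesses are forced into a
restricted shape.

We use this terminology for indexed separators, with a different
kind of limit. The ideals in~\cite{Zetzsche2018} are regular languages,
and they forget how the exponents in a word $v_1^{k_1}\cdots v_n^{k_n}$
compare. Likewise, downward closures of indexed languages are well
understood~\cite{Zetzsche2015,MandelMascleZetzsche2026}, but the downward
closure of $O_2$ contains every word. We therefore keep the ratios of the
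exponents, which turns a loop pattern into a polygon. We show that a small
change to a polygon forces all derivations of its witnesses to use only
factors with a small horizontal displacement. A second change does the
same for the vertical displacement. A walk that encloses a disc has no
derivation with both properties.

Two of the ingredients have precursors. Lemma~\ref{lem:balance} is a
replacement argument in the spirit of Gilman's shrinking
lemma~\cite{Gilman1996}. The use of oscillations at many scales to defeat
a bounded number of intervals appears in the lower bounds of Chistikov and
Vyalyi for re-pairing brackets~\cite{ChistikovVyalyi2020} and
in~\cite{BishopEtAl2025}.

\section{Preliminaries}
Let $\Sigma=\{a,\bar a,b,\bar b\}$, and write $\eword$ for the empty word.
The \emph{effect} is the morphism $\delta\colon\Sigma^*\to\Z^2$ with
$\delta(a)=-\delta(\bar a)=(1,0)$ and $\delta(b)=-\delta(\bar b)=(0,1)$.
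We set $O_2=\delta^{-1}(0)$. The language $Q_2\subseteq O_2$ consists of
those words in which every prefix has its effect in $\N^2$. It is the
shuffle of the Dyck languages over $\{a,\bar a\}$ and $\{b,\bar b\}$.

An \emph{indexed grammar} $G$ has a finite set $V$ of nonterminals, a
start symbol $A_0\in V$, a finite stack alphabet $F$, and finitely many
rules. A \emph{derivation tree} is a finite ordered tree with labels
$A[\gamma]$, where $A\in V$ and $\gamma\in F^*$. Its root is labeled
$A_0[\eword]$, and each node $A[\gamma]$ obeys a rule of one of four
forms:
\begin{itemize}
\item $A\to BC$: the node has children $B[\gamma]$ and $C[\gamma]$.
\item $A\to B\varphi$ with $\varphi\in F$: its only child is
  $B[\varphi\gamma]$.
\item $A\varphi\to B$ with $\varphi\in F$: we have
  $\gamma=\varphi\gamma'$, and its only child is $B[\gamma']$.
\item $A\to u$, where $u$ is a letter or $\eword$: it is a leaf and
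  outputs $u$.
\end{itemize}
The outputs of the leaves, read from left to right, form a word of $L(G)$.
The languages $L(G)$ are exactly the \emph{indexed languages}, and this
class is closed under inverse morphisms~\cite{Aho1968}. Every node counts
as its own ancestor and descendant. Two nodes are \emph{incomparable} if
neither is an ancestor of the other.

We write $\norm{\cdot}$ for the maximum norm of vectors and the supremum
norm of functions, and $|S|$ for the Lebesgue measure of $S\subseteq\R$.
Unless written otherwise, an \emph{interval} is a set
$(s,t]\subseteq(0,1]$, possibly empty. For an integer $K\ge1$, a
\emph{$K$-set} is a union of at most $K$ intervals. It has at most $2K$
boundary points. A \emph{chain} is a finite family of sets that is
linearly ordered by inclusion.

A \emph{profile} is a continuous function $f\colon[0,1]\to\R$ with
$f(0)=f(1)=0$, together with a partition of $(0,1]$ into finitely many
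non-empty intervals, its \emph{pieces}, on each of which $f$ is affine.
The pieces need not be maximal. For a $K$-set $S$, let
$\Delta_f(S)=\int_S f'$. Thus $\Delta_f((s,t])=f(t)-f(s)$, and
\begin{equation}\label{eq:robust}
  |\Delta_f(S)-\Delta_g(S)|\le 2K\norm{f-g}.
\end{equation}

\section{Adherences and main results}\label{sec:results}
We now define our limit objects, state the main results, and derive some
consequences.

\subsection*{Polygons and witnesses} A \emph{polygon} is a pair
$\Gamma=(x,y)$ of profiles, viewed as a closed curve that starts at the
origin. We set $\Delta_\Gamma=(\Delta_x,\Delta_y)$. Polygons form a metric
space under the supremum norm.

Let $\eta>0$. An \emph{$\eta$-witness} for $\Gamma$ is a word
$c_1\cdots c_\ell$ with $c_p\in\Sigma$, together with a \emph{scale}
$N\ge1/\eta$ and \emph{parameters} $0=s_0\le s_1\le\cdots\le s_\ell=1$,
such that
\[ s_p-s_{p-1}\le\eta \quad\text{and}\quad
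   \norm{\delta(c_1\cdots c_p)/N-\Gamma(s_p)}\le\eta
   \qquad(1\le p\le\ell). \]
The \emph{adherence} $\Adh{L}$ of $L\subseteq\Sigma^*$ is the set of
polygons that have an $\eta$-witness in $L$ for every $\eta>0$. If
$\norm{\Gamma-\Gamma'}\le\eta'$, then an $\eta$-witness for $\Gamma$ is an
$(\eta+\eta')$-witness for $\Gamma'$, with the same scale and parameters.
In particular, adherences are closed sets.

As in~\cite{Zetzsche2018}, loop patterns provide witnesses.
\begin{lem}\label{lem:patterns}
  For every polygon $\Gamma$ and $\eta>0$, there are words
  $v_1,\ldots,v_n$ such that for each $k\ge1$, the word
  $v_1^k\cdots v_n^k$ lies in $O_2$ and is an $\eta$-witness for $\Gamma$.
  If both coordinates of $\Gamma$ are non-negative, these words can be
  chosen in $Q_2$.
\end{lem}

\subsection*{Main result} By Lemma~\ref{lem:patterns}, every polygon
belongs to $\Adh{O_2}$. Indexed subsets of $O_2$ behave very differently.
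\begin{thm}\label{thm:adherence}
  Let $L\subseteq O_2$ be an indexed language. Then $\Adh{L}$ is nowhere
  dense. Moreover, it misses some polygon with non-negative coordinates.
\end{thm}
This is a criterion for inseparability: if $\Adh{L'}$ has an interior
point, then no indexed language includes $L'$ and is disjoint from
$\Sigma^*\setminus O_2$.

\begin{thm}\label{thm:main}
  None of the languages $O_2$, $Q_2$ and $\MIX$ is indexed.
\end{thm}
For $O_2$ and $Q_2$, combine Theorem~\ref{thm:adherence} with
Lemma~\ref{lem:patterns}. For MIX, note that $O_2$ is its inverse image
under the morphism $a\mapsto a$, $\bar a\mapsto bc$, $b\mapsto b$,
$\bar b\mapsto ac$.

\subsection*{Applications} Well-nested multiple context-free languages are
generated by non-duplicating macro grammars~\cite{Kanazawa2009} and are
therefore indexed~\cite{Fischer1968}. ET0L languages are indexed as
well~\cite{RozenbergSalomaa1980}.
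\begin{cor}
  MIX and $O_2$ are neither well-nested multiple context-free nor ET0L.
\end{cor}

If a finitely generated group contains $\Z^2$, then $O_2$ is an inverse
morphic image of its word problem.
\begin{cor}
  A finitely generated group with an indexed word problem has no subgroup
  isomorphic to $\Z^2$.
\end{cor}
A virtually polycyclic group without such a subgroup is virtually cyclic,
and a right-angled Artin group without one is free. Hence, within these
two classes, the groups with an indexed word problem are exactly the
virtually free ones.

The next three sections establish Theorem~\ref{thm:adherence}. We fix an
indexed grammar $G$ with $L(G)\subseteq O_2$ throughout. All proofs that
do not appear in the main text are given in full in the appendix.

\section{Derivation trees}\label{sec:trees}
This section collects what we need to know about $G$. For a node $\nu$ of
a derivation tree, let $\delta(\nu)$ be the effect of the word produced by
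its subtree. Replacing this subtree by another valid subtree with the same
root label yields a word of $O_2$ again. So the new subtree also has
effect $\delta(\nu)$. In particular:
\begin{obs}\label{obs:label}
  Nodes of a derivation tree with equal labels have equal effects.
\end{obs}

The \emph{level} of a node is the length of its stack. A \emph{cut} is a
set of pairwise incomparable nodes that all carry the same stack. By
Observation~\ref{obs:label}, a cut exhibits at most $|V|$ effects, however
large it is. The \emph{holes} of a node $\mu$ are the topmost nodes among
its descendants of smaller level. They form a cut $H(\mu)$, which is empty
if $\mu$ has level $0$.

\subsection*{Balance} The first lemma says that small holes can be
neglected, regardless of how many there are. We use the convention
$\max\emptyset=0$.
\begin{lem}\label{lem:balance}
  For every $K\ge 1$, there is a constant $c(K)\ge1$ with the following
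  property. If $\mu$ is a node of a derivation tree and
  $H'\subseteq H(\mu)$ has at most $K$ elements, then
  \[ \Bigl\lVert\delta(\mu)-\sum_{h\in H'}\delta(h)\Bigr\rVert
     \le c(K)\Bigl(1+\max_{h\in H(\mu)\setminus H'}\norm{\delta(h)}\Bigr). \]
\end{lem}

\subsection*{Unwinding a stack} To bound the effect of a node $\nu$, we
pop its stack one symbol at a time. This produces a sequence of cuts $C_j$
below $\nu$. The same symbols may also be popped outside of the subtree at
$\nu$. We therefore keep track of the ancestors $\mu_j$ at which they were
introduced.
\begin{lem}\label{lem:unwind}
  Let $\nu$ be a node of level $n$. There are ancestors
  $\mu_0,\ldots,\mu_n$ of $\nu$, each an ancestor of the next, and cuts
  $C_0,\ldots,C_{n+1}$ of descendants of $\nu$ such that:
  \begin{enumerate}[label=(\roman*)]
  \item $C_0=\emptyset$, $C_{n+1}=\{\nu\}$, and
    $C_j=\bigcup_{\mu\in C_{j+1}}H(\mu)$ for $j\le n$.
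  \item For $j\le n$, we have $C_j\subseteq H(\mu_j)$, and all other nodes
    of $H(\mu_j)$ are incomparable with $\nu$.
  \item For $j<n$, each node of $H(\mu_j)$ is either incomparable with
    $\mu_{j+1}$ or a descendant of a node in $H(\mu_{j+1})$.
  \end{enumerate}
\end{lem}

\section{Thin and sparse profiles}\label{sec:profiles}
This section constructs the profiles that will restrict the derivations.
It does not involve the grammar. We need two properties, one to counter
Lemma~\ref{lem:balance} and one to counter Observation~\ref{obs:label}.

\subsection*{Thinness} A profile $f$ is \emph{$(K,\rho,\eps)$-thin} if for
every chain $\mathcal S$ of $K$-sets $S$ with $|\Delta_f(S)|\le\rho$, the
set
\[ \bigcup_{S\in\mathcal S}\,\bigl[\,|S|-\rho,\ |S|+\rho\,\bigr] \]
has measure at most $\eps$. Informally, a $K$-set that keeps $\Delta_f$
close to zero has to do almost all of its growing in jumps. Thinness is
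preserved when $\rho$ decreases.

\subsection*{Sparseness} Let $0<\lambda'\le\lambda$. A profile $f$ is
\emph{$\theta$-sparse on $[\lambda',\lambda]$} if there is a $\xi>0$,
called a \emph{slack}, with the following property. For all
$T\in[\lambda',\lambda]$ and $Y\in\R$, every finite family of pairwise
disjoint intervals $I$ with
\[ \bigl||I|-T\bigr|\le\xi \quad\text{and}\quad |\Delta_f(I)-Y|\le\xi \]
has total length at most $\theta$. Thus, arcs of the graph of $f$ with
nearly the same chord cover only a small part of it. If this holds on
$[\lambda',\lambda]$ for every $\lambda'\in(0,\lambda]$, we call $f$
\emph{$\theta$-sparse below $\lambda$}.

By~\eqref{eq:robust}, both properties survive small perturbations.
\begin{obs}\label{obs:open}
  If $f$ is $(K,\rho,\eps)$-thin and $\norm{g-f}\le\rho/(4K)$, then $g$ is
  $(K,\rho/2,\eps)$-thin. If $f$ is $\theta$-sparse on
  $[\lambda',\lambda]$ with slack $\xi$ and $\norm{g-f}\le\xi/4$, then so
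  is $g$, with slack $\xi/2$.
\end{obs}

\subsection*{Combining both} Thinness is obtained by adding sawtooth
functions of rapidly decreasing amplitude. Each of them forces a slowly
growing set to keep a boundary point on one of its falling edges. With
$2K+1$ disjoint families of falling edges, a $K$-set runs out of boundary
points.

A sawtooth has many equal chords, so it threatens sparseness. We therefore
work on one short piece at a time. Call a profile \emph{$\theta$-fine} if
its pieces have length at most $\theta$ and their slopes are non-zero and
pairwise distinct.
\begin{lem}\label{lem:thinning}
  Let $g$ be $\theta$-fine and $3\theta$-sparse below $\lambda$, and let
  $K\ge1$ and $\alpha,\eps>0$. Then there is a $\theta$-fine profile $f$
  with $g\le f\le g+\alpha$ that is $3\theta$-sparse below $\lambda$ and
  $(K,\rho,\eps)$-thin for some $\rho>0$.
\end{lem}

Iterating this lemma gives a profile with both properties on many
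successive ranges of lengths.
\begin{prop}\label{prop:profile}
  Let $y$ be a profile, $m\ge1$, $\alpha,\eps>0$, and
  $B\colon\N\to[1,\infty)$. There are a profile $f$ with non-zero slopes
  and $y\le f\le y+\alpha$, and numbers $\lambda_0>\cdots>\lambda_m>0$ and
  $\eps\ge\theta_1\ge\cdots\ge\theta_m>0$, such that for $1\le i\le m$ and
  $K_i=\lceil1/\lambda_{i-1}\rceil+1$:
  \begin{enumerate}[label=(\alph*)]
  \item $f$ is $(K_i,B(K_i)\theta_i,\eps)$-thin.
  \item $\lambda_i\le\theta_i$, and $|\Delta_f(I)|\le\theta_i$ for every
    interval $I$ with $|I|\le\lambda_i$.
  \item $f$ is $3\theta_i$-sparse on $[\lambda_m,\lambda_i]$.
  \end{enumerate}
\end{prop}

\section{Derivations of witnesses}\label{sec:witnesses}
Consider an $\eta$-witness for a polygon $\Gamma$ and a derivation tree of
its word. If the subtree at $\nu$ outputs the letters at positions
$p+1,\ldots,q$, we set $I(\nu)=(s_p,s_q]$ and call $|I(\nu)|$ the
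\emph{length} of $\nu$. The interval of a node includes those of its
descendants, incomparable nodes have disjoint intervals, and
\begin{equation}\label{eq:approx}
  \norm{\delta(\nu)/N-\Delta_\Gamma(I(\nu))}\le2\eta.
\end{equation}
Theorem~\ref{thm:adherence} will follow by applying the next proposition
twice.

\begin{prop}\label{prop:flat}
  Let $(x,y)$ be a polygon in which $x$ has non-zero slopes, and let
  $\eps>0$. There are a profile $f$ with non-zero slopes and
  $y\le f\le y+\eps$, and an $\eta>0$, such that
  \[ |\Delta_x(I(\nu))|\le\eps \]
  for every node $\nu$ of every derivation tree of every $\eta$-witness
  for $(x,f)$. The same holds with the two coordinates exchanged.
\end{prop}

By symmetry, it suffices to prove the first statement. We begin by fixing
the constants. Suppose $x$ has $r$ pieces. Choose $\Lambda\ge1$ such that
its slopes have absolute values in $[1/\Lambda,\Lambda]$, and set
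\begin{gather*}
  \kappa=(|V|+1)r,\qquad m=4\kappa+1,\qquad \eps'=\eps/(\Lambda m),\\
  b(K)=2K+4\Lambda c(K),\qquad B(K)=K\,b(K)+9\kappa.
\end{gather*}
Apply Proposition~\ref{prop:profile} with $\alpha=\eps$ and with $\eps'$
in place of $\eps$. This yields $f$ and the numbers $\lambda_i$,
$\theta_i$, $K_i$. Finally, choose $0<\eta\le\theta_m$ so that
$4\Lambda\eta$ is smaller than every difference $\lambda_{i-1}-\lambda_i$
and is a slack in every instance of~(c).

Let $\Gamma=(x,f)$, and fix a derivation tree of an $\eta$-witness for
$\Gamma$. The argument has three parts.

\subsection*{Part I: Gaps in cuts} An index $i\in\{1,\ldots,m\}$ is a
\emph{gap} of a cut if no node of the cut has its length in
$(\lambda_i,\lambda_{i-1}]$. A cut has few effects, and on a piece of $x$,
the effect of a node nearly determines its length. Together with
sparseness, this gives the following.
\begin{lem}\label{lem:cuts}
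  Let $C$ be a cut.
  \begin{enumerate}[label=(\roman*)]
  \item All but at most $2\kappa$ indices are gaps of $C$.
  \item For $1\le i\le m$, the nodes of $C$ whose length is in
    $(\lambda_m,\lambda_i]$ have total length at most $3\kappa\theta_i$.
  \end{enumerate}
\end{lem}

\subsection*{Part II: Balanced sets} For a node $\mu$ and $1\le i\le m$,
let
\[ S^i(\mu)=I(\mu)\setminus
   \bigcup\,\{I(h)\mid h\in H(\mu),\ |I(h)|>\lambda_i\}. \]
At a gap, the holes split into a bounded number of long ones and
arbitrarily many very short ones. This is the situation of
Lemma~\ref{lem:balance}.
\begin{lem}\label{lem:sets}
  If $i$ is a gap of $H(\mu)$, then $S^i(\mu)$ is a $K_i$-set and
  \[ \norm{\Delta_\Gamma(S^i(\mu))}\le b(K_i)\theta_i. \]
\end{lem}

\subsection*{Part III: Summing along the stack} Now unwind the stack of a
node $\nu$ as in Lemma~\ref{lem:unwind}. The sets $S^i(\mu_j)$ grow as $j$
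decreases, and we use the two coordinates of Lemma~\ref{lem:sets} in
different ways. The second coordinate, applied to the nodes $\mu_j$, lets
us invoke thinness: almost all of the growth happens in jumps. The first
coordinate, applied to the nodes of $C_{j+1}$, shows that a jump
contributes almost nothing to $\Delta_x(I(\nu))$. Different steps may need
different gaps, and Lemma~\ref{lem:cuts}(ii) allows us to compare them.
The resulting estimate, carried out in Appendix~\ref{app:flat}, proves
Proposition~\ref{prop:flat}.

\subsection{Nowhere density} It remains to combine the two directions.

\begin{proof}[Proof of Theorem~\ref{thm:adherence}]
  Let $L=L(G)$. Call a polygon $\Gamma=(x,y)$ \emph{winding} if $x$ has
  non-zero slopes and $\Gamma$ has a non-zero winding number around some
  point outside its image. We claim that for every winding $\Gamma$ and
  every sufficiently small $\eps>0$, some polygon $\Gamma_2$ with
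  $\Gamma\le\Gamma_2\le\Gamma+(\eps,\eps)$ lies outside $\Adh{L}$.

  Suppose $\Gamma$ winds around a point $z$ at Euclidean distance $d>0$
  from its image, and let $\eps\le d/3$. Let
  $\vartheta\colon[0,1]\to\R$ be a continuous polar angle of
  $\Gamma(s)-z$. Proposition~\ref{prop:flat} yields a polygon
  $\Gamma_1=(x,y_1)$ and a number $\eta_1>0$. Apply it again to
  $\Gamma_1$, with the coordinates exchanged and with
  $\min(\eps,\eta_1/2)$ in place of $\eps$. This yields
  $\Gamma_2=(x_2,y_1)$ and $\eta_2>0$. Choose
  $0<\eta\le\min(\eta_1/2,\eta_2)$ so that $\vartheta$ changes by less
  than $\pi/2$ on every interval of length at most $\eta$.

  Suppose $L$ contains an $\eta$-witness for $\Gamma_2$, and take a
  derivation tree for it. With the same scale and parameters, the word is
  also an $\eta_1$-witness for $\Gamma_1$. Hence every node $\nu$, with
  $I(\nu)=(s,t]$, satisfies $|x(t)-x(s)|\le\eps$ and
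  $|y_1(t)-y_1(s)|\le\eps$. The latter gives $|y(t)-y(s)|\le2\eps$. So the
  Euclidean distance between $\Gamma(s)$ and $\Gamma(t)$ is less than $d$,
  and the angle that they span at $z$ is less than $\pi/2$.

  We show $|\vartheta(t)-\vartheta(s)|<\pi/2$ for all nodes, by induction
  from the leaves. A leaf has length at most $\eta$. A node with one child
  has the same interval as that child. For a node with two children, the
  induction hypothesis gives $|\vartheta(t)-\vartheta(s)|<\pi$. This
  number therefore equals the angle spanned at $z$, which is less than
  $\pi/2$. At the root, we obtain $|\vartheta(1)-\vartheta(0)|<\pi/2$,
  although the winding number is non-zero. This contradiction proves the
  claim.

  Winding polygons are dense. Indeed, write a polygon with at least three
  edges. Its signed area is a non-zero polynomial in the coordinates of
  the vertices other than the base point. So an arbitrarily small
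  perturbation of these vertices makes the area and all slopes of $x$
  non-zero. Since the signed area is the integral of the winding number,
  the result is winding. By the claim, the closed set $\Adh{L}$ thus has a
  dense complement, so it is nowhere dense.

  For the second statement, apply the claim to the triangle with vertices
  $(0,0)$, $(2,1)$ and $(1,2)$.
\end{proof}

\subsection*{Future work} Our result does not decide whether every group
with an indexed word problem is virtually free. Among the groups without
$\Z^2$ as a subgroup, natural next cases are hyperbolic surface groups,
the Baumslag--Solitar group $BS(1,2)$, and the lamplighter group.
Observation~\ref{obs:label} holds in every group, but
Lemma~\ref{lem:balance} uses commutativity.

\appendix

\section{Proof of Lemma~\ref{lem:patterns}}
\begin{proof}
  Choose an integer $n\ge1/\eta$ such that
  $\norm{\Gamma(j/n)-\Gamma((j-1)/n)}\le\eta/2$ for $1\le j\le n$, and let
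  $N\ge4/\eta$. Let $P_j\in\Z^2$ be obtained from $N\Gamma(j/n)$ by
  rounding both coordinates down. Define $v_j$ as $a\bar a$ followed by a
  shortest word of effect $P_j-P_{j-1}$. Since $P_0=P_n=0$, the word
  $v_1^k\cdots v_n^k$ lies in $O_2$.

  Use the scale $kN$, and give every position in the factor $v_j^k$ the
  parameter $j/n$. The effect of a prefix that ends in this factor lies in
  the axis-parallel rectangle spanned by $kP_{j-1}$ and $kP_j$, or in its
  translate by $(1,0)$. After division by $kN$, it is within
  $\eta/2+2/N\le\eta$ of $\Gamma(j/n)$. If $\Gamma$ is non-negative, then
  all these effects lie in $\N^2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:balance}}
\begin{proof}
  Write the label of $\mu$ as $A[\varphi\gamma]$, where either
  $\varphi\in F$ or $\varphi=\gamma=\eword$. All holes of $\mu$ carry the
  stack $\gamma$. Take the subtree at $\mu$, remove everything strictly
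  below the holes, and delete $\gamma$ from the bottom of all stacks. The
  result is a partial derivation tree with root $A[\varphi]$ whose
  \emph{open} leaves are the holes. Mark the open leaves that come from
  $H'$, and call the marked tree a \emph{frame}.

  The \emph{signature} of the frame consists of $A$, $\varphi$, the
  multiset of nonterminals at marked leaves, and the set of nonterminals
  at unmarked open leaves. Frames with at most $K$ marks have finitely
  many signatures. For each such signature that occurs in some derivation
  tree, fix one frame with this signature. Let $c(K)\ge1$ bound the number
  of leaves in these fixed frames.

  Given $\mu$ and $H'$, take the fixed frame with their signature and
  append $\gamma$ to all of its stacks. At the marked leaves, attach the
  subtrees of the nodes in $H'$, using each exactly once. At each unmarked
  open leaf, attach a copy of the subtree of an equally labeled node of
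  $H(\mu)\setminus H'$. The result is a valid subtree with root
  $A[\varphi\gamma]$, so its effect is $\delta(\mu)$. This effect is the
  sum of $\sum_{h\in H'}\delta(h)$ and at most $c(K)$ further terms. Each
  of these terms either has norm at most $1$ or equals $\delta(h)$ for
  some $h\in H(\mu)\setminus H'$.
\end{proof}

\section{Proof of Lemma~\ref{lem:unwind}}
\begin{proof}
  The root has level $0$, and the levels of adjacent nodes differ by at
  most one. Let $\mu_j$ be the highest ancestor of $\nu$ such that all
  nodes on the path from $\mu_j$ to $\nu$ have level at least $j$. Then
  $\mu_j$ has level exactly $j$, and for $j<n$ it is an ancestor of
  $\mu_{j+1}$. Let $C_j$ be the set of topmost nodes of level $j-1$ in the
  subtree at $\nu$. Their stacks consist of the bottom $j-1$ symbols of
  the stack of $\nu$, so $C_j$ is a cut. Clearly, $C_0=\emptyset$ and
  $C_{n+1}=\{\nu\}$.

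  For $j\le n$, a path that descends from $\nu$ reaches level $j$ before
  it reaches level $j-1$. This implies~(i).

  No hole of $\mu_j$ lies on the path from $\mu_j$ to $\nu$. Hence the
  holes of $\mu_j$ that are comparable with $\nu$ are exactly the topmost
  nodes of level $j-1$ below $\nu$. This is~(ii).

  For the same reason, a hole of $\mu_j$ that is comparable with
  $\mu_{j+1}$ lies below $\mu_{j+1}$. The path from $\mu_{j+1}$ to this
  hole leads from level $j+1$ to level $j-1$. Its first node of level $j$
  belongs to $H(\mu_{j+1})$, which proves~(iii).
\end{proof}

\section{Proofs for Section~\ref{sec:profiles}}

\begin{lem}\label{lem:generic}
  Let $g$ be a profile whose pieces have length at most $\theta$, and let
  $P$ be a union of at least two consecutive pieces. Suppose the slopes
  outside $P$ are non-zero and pairwise distinct. Then for every
  $\alpha>0$, there is a $\theta$-fine profile $\hat g$ with the same
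  pieces that agrees with $g$ outside $P$ and satisfies
  $g\le\hat g\le g+\alpha$.
\end{lem}
\begin{proof}
  Raise the values at the subdivision points in the interior of $P$ by
  amounts in $(0,\alpha)$. Let $\ell_1,\ldots,\ell_q>0$ be the lengths of
  the pieces in $P$. Their slopes $(\sigma_1,\ldots,\sigma_q)$ then range
  over a non-empty relatively open subset of the hyperplane
  $\sum_i\ell_i\sigma_i=\Delta_g(P)$. We must avoid finitely many
  equations of the forms $\sigma_i=\sigma_j$ with $i\ne j$ and
  $\sigma_i=\text{const}$. Since $q\ge2$, none of them holds on the entire
  hyperplane.
\end{proof}

\begin{lem}\label{lem:sparse}
  Let $g$ be a $\theta$-fine profile with $n$ pieces.
  \begin{enumerate}[label=(\roman*)]
  \item Every profile $f$ that agrees with $g$ outside one piece of $g$ is
    $3\theta$-sparse below $\theta/(2n)$.
  \item If $g$ is $3\theta$-sparse below $\lambda$, then there is an
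    $\alpha>0$ such that every $f$ as in~(i) with $\norm{f-g}\le\alpha$ is
    $3\theta$-sparse below $\lambda$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $P$ be the exceptional piece. Let $M$ bound the absolute values of
  the slopes of $g$, and let $\zeta>0$ be the least distance between two
  of these slopes. Given $0<\lambda'\le\theta/(2n)$, choose
  $0<\xi<\lambda'$ with $2(M+1)\xi<\zeta\lambda'$. Consider
  $T\in[\lambda',\theta/(2n)]$, $Y\in\R$, and a family of disjoint
  intervals as in the definition of sparseness. Each member has length at
  most $\theta/n$.

  A member that is not contained in a piece of $g$ has a subdivision point
  in its interior. There are fewer than $n$ such members, so their total
  length is at most $\theta$. The members inside $P$ also have total
  length at most $\theta$. If a member lies in another piece, of slope
  $\sigma$, then $|\sigma T-Y|\le(M+1)\xi$. By the choice of $\xi$, at
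  most one slope of $g$ satisfies this inequality. Hence the remaining
  members lie in a single piece and contribute at most $\theta$. This
  proves~(i).

  For~(ii), we may assume $\lambda>\theta/(2n)$. The range
  $[\theta/(2n),\lambda]$ is covered by Observation~\ref{obs:open}, and
  all smaller lengths are covered by~(i).
\end{proof}

A \emph{step} of a chain $S_0\subseteq\cdots\subseteq S_q$ is one of the
sets $S_j\setminus S_{j-1}$.

\begin{lem}\label{lem:sawtooth}
  Let $P$ be a piece of a $\theta$-fine profile $g$, and let $K\ge1$,
  $\alpha>0$ and $0<\beta<1$. There are a $\theta$-fine profile $\hat g$
  and a $\rho>0$ such that:
  \begin{enumerate}[label=(\roman*)]
  \item We have $g\le\hat g\le g+\alpha$. Outside $P$, the two profiles
    agree and have the same pieces. The pieces of $\hat g$ inside $P$ are
    divided into \emph{ramps} and \emph{drops}, and the drops have total
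    length $\beta|P|$.
  \item Let $f$ be a profile with $\norm{f-\hat g}\le\rho/K$. Consider a
    chain of $K$-sets $S$ with $|\Delta_f(S)|\le\rho$, none of which has a
    boundary point in the interior of a drop. Then the steps of measure at
    most $\rho$ together cover a subset of $P$ of measure at most
    $\beta|P|$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $M>0$ bound the absolute values of the slopes of $g$, and set
  $\sigma=2M/(\beta|P|)$. Note that $\sigma\ge M$. Divide $P$ into periods
  of equal length $\tau$, where $\sigma\tau\le\alpha/2$. Split each period
  into a ramp of length $(1-\beta)\tau$ followed by a drop of length
  $\beta\tau$. Let $z$ be the profile that vanishes outside $P$, rises
  with slope $\sigma$ on each ramp, and returns to $0$ on each drop.
  Choose $\rho>0$ with
  \[ \rho\le\tau/4,\qquad 10\rho<\sigma\tau/2,\qquad
     10\rho\,(4/\tau+1)\le M. \]
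  Lemma~\ref{lem:generic} yields a $\theta$-fine $\hat g$ that agrees with
  $g$ outside $P$ and satisfies
  $g+z\le\hat g\le g+z+\min(\alpha/2,\rho/K)$. This gives~(i).

  Let $S$ be a member of a chain as in~(ii). Since
  $\norm{f-(g+z)}\le2\rho/K$, inequality~\eqref{eq:robust} gives
  $|\Delta_{g+z}(S)|\le5\rho$. The interior of each drop $D$ is either
  contained in $S$ or disjoint from it, and
  $\Delta_z(D)=\sigma|D|-\sigma\tau$. Hence
  $\Delta_z(S)\in\sigma|S\cap P|+\sigma\tau\Z$. It follows that
  \[ u(S)=\sigma|S\cap P|+\Delta_g(S) \]
  is within $5\rho$ of a multiple of $\sigma\tau$.

  A step of measure at most $\tau/4$ changes $u$ by at most
  $(\sigma+M)\tau/4\le\sigma\tau/2$. Since $10\rho<\sigma\tau/2$, it does
  not change that multiple. Split the chain at all steps of measure
  greater than $\tau/4$. This leaves at most $4/\tau+1$ segments. If a
  segment leads from $S$ to $S'$, then $|u(S')-u(S)|\le10\rho$, and thus
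  \[ \sigma\,|(S'\setminus S)\cap P|\le10\rho+M\,|S'\setminus S|. \]
  The sets $S'\setminus S$ of distinct segments are disjoint. Summing over
  the segments, we see that they cover a subset of $P$ of measure at most
  \[ \frac{10\rho\,(4/\tau+1)+M}{\sigma}\le\frac{2M}{\sigma}=\beta|P|. \]
  Every step of measure at most $\rho$ lies within a segment.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:thinning}}
\begin{proof}
  Let $R=2K+1$, and choose $0<\beta<1$ with $R(R+1)\beta\le\eps$. We
  perform $R$ rounds. In each round, we apply Lemma~\ref{lem:sawtooth},
  with the constants $K$ and $\beta$, to all \emph{active} pieces, one
  after the other. In the first round, all pieces of $g$ are active. In
  each later round, the active pieces are the ramps created in the
  preceding round. Thus, drops from different rounds are disjoint, and the
  drops of any one round have total length at most $\beta$.

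  Number the finitely many applications $t=1,2,\ldots$. Let $g_t$ and
  $\rho_t$ be the results of the $t$-th application, and let $g_0=g$. We
  choose its amplitude $\alpha_t$ so small that
  \begin{itemize}
  \item Lemma~\ref{lem:sparse}(ii) applies to $g_{t-1}$ with $\alpha_t$,
  \item $\alpha_t\le2^{-t}\alpha$, and
  \item $\alpha_t\le2^{-t}\rho_s/K$ for all $1\le s<t$.
  \end{itemize}
  By induction, every $g_t$ is $\theta$-fine and $3\theta$-sparse below
  $\lambda$. The last profile $f$ satisfies $g\le f\le g+\alpha$ and
  $\norm{f-g_t}\le\rho_t/K$ for all $t\ge1$. Let $\rho_*=\min_t\rho_t$,
  and choose $0<\rho\le\rho_*$ with $2\rho\,(1/\rho_*+1)\le\beta$.

  Consider a chain of $K$-sets $S$ with $|\Delta_f(S)|\le\rho$. Each
  member has fewer than $R$ boundary points. So we can assign to it a
  round such that no drop of this round has one of these points in its
  interior.

  Fix a round, and consider the subchain of the sets assigned to it. Call
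  a step of this subchain \emph{small} if its measure is at most $\rho_*$.
  By Lemma~\ref{lem:sawtooth}(ii), the small steps cover measure at most
  $\beta|P|$ in each piece $P$ that is active in this round. The
  complement of the active pieces consists of earlier drops and has
  measure at most $(R-1)\beta$. Hence the small steps have total measure
  at most $R\beta$. There are at most $1/\rho_*$ other steps. Therefore,
  the union of the sets $[\,|S|-\rho,|S|+\rho\,]$ over the subchain has
  measure at most
  \[ R\beta+2\rho\,(1/\rho_*+1)\le(R+1)\beta. \]
  Summing over the $R$ rounds shows that $f$ is $(K,\rho,\eps)$-thin.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:profile}}
\begin{proof}
  We construct profiles $y\le g_0\le\cdots\le g_m$ and positive numbers
  $\theta_i,\lambda_i,\alpha_i$. Each $g_i$ will be $\theta_i$-fine with
  $n_i$ pieces, and we will have $\lambda_i\le\theta_i/(2n_i)$. By
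  Lemma~\ref{lem:sparse}(i), $g_i$ is then $3\theta_i$-sparse below
  $\lambda_i$. Let $U_i$ denote the set of profiles within distance
  $\alpha_i$ of $g_i$. These sets will decrease with $i$.

  Set $\theta_0=1$ and $\alpha_0=\alpha/2$. Subdivide $y$ into at least
  two pieces. Lemma~\ref{lem:generic} with $P=(0,1]$ yields a $1$-fine
  $g_0$ with $y\le g_0\le y+\alpha/2$. Set $\lambda_0=1/(2n_0)$.

  Let $1\le i\le m$. The number $K_i$ is determined by $\lambda_{i-1}$.
  Lemma~\ref{lem:thinning} yields a $\rho>0$ and a profile $h$ with
  $g_{i-1}\le h\le g_{i-1}+\alpha_{i-1}/2$ that is $3\theta_{i-1}$-sparse
  below $\lambda_{i-1}$ and $(K_i,\rho,\eps)$-thin. Set
  \[ \theta_i=\min\{\theta_{i-1},\ \eps,\ \rho/(2B(K_i))\}. \]
  Subdivide the pieces of $h$ into $n_i$ pieces of length at most
  $\theta_i$. Choose $0<\lambda_i<\lambda_{i-1}$ with
  $\lambda_i\le\theta_i/(2n_i)$ such that $|\Delta_h(I)|\le\theta_i/2$
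  whenever $|I|\le\lambda_i$.

  By Observation~\ref{obs:open} and~\eqref{eq:robust}, there is an
  $\alpha_i\in(0,\alpha_{i-1}/4]$ such that every profile within distance
  $2\alpha_i$ of $h$ satisfies (a) and~(b) for this $i$ and is
  $3\theta_{i-1}$-sparse on $[\lambda_i,\lambda_{i-1}]$. By
  Lemma~\ref{lem:generic}, there is a $\theta_i$-fine $g_i$ with $n_i$
  pieces and $h\le g_i\le h+\alpha_i$. Then $U_i\subseteq U_{i-1}$, and
  all members of $U_i$ have the properties just listed.

  The profile $f=g_m$ has non-zero slopes and lies in every $U_i$. Hence
  it satisfies $y\le f\le y+\alpha$ as well as (a) and~(b). It is
  $3\theta_j$-sparse on $[\lambda_{j+1},\lambda_j]$ for each $j<m$ and
  $3\theta_m$-sparse below $\lambda_m$. Since the $\theta_j$ are
  non-increasing, (c) follows.
\end{proof}

\section{Proofs for Section~\ref{sec:witnesses}}

\subsection{Proof of Lemma~\ref{lem:cuts}}
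\begin{proof}
  Discard the nodes of length $0$, and divide the remaining nodes of $C$
  into classes. Two nodes share a class if they have the same nonterminal
  and their intervals lie in the same piece of $x$. A node whose interval
  lies in no piece of $x$ forms a class of its own. Since the intervals
  are disjoint, there are fewer than $r$ nodes of the latter kind. So
  there are at most $\kappa$ classes.

  Nodes in the same class have the same label, and hence the same effect
  by Observation~\ref{obs:label}. By~\eqref{eq:approx}, the values of
  $\Delta_x$ on their intervals differ by at most $4\eta$, and so do the
  values of $\Delta_f$. Their lengths therefore differ by at most
  $4\Lambda\eta$. This is less than the width of each range
  $(\lambda_i,\lambda_{i-1}]$, so a class meets at most two of these
  ranges. This proves~(i).

  For~(ii), suppose a class contains a node $h$ of length
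  $T\in(\lambda_m,\lambda_i]$, and let $Y=\Delta_f(I(h))$. Since
  $4\Lambda\eta$ is a slack in Proposition~\ref{prop:profile}(c), the
  entire class has total length at most $3\theta_i$. Now sum over the
  classes.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sets}}
\begin{proof}
  Let $H'$ be the set of holes of $\mu$ that are longer than $\lambda_i$.
  Since $i$ is a gap, they are even longer than $\lambda_{i-1}$. So $H'$
  has at most $K_i-1$ elements, and $S^i(\mu)$ is a $K_i$-set.

  Every other hole $h$ satisfies
  $\norm{\Delta_\Gamma(I(h))}\le\Lambda\theta_i$ by
  Proposition~\ref{prop:profile}(b). Hence~\eqref{eq:approx} gives
  $\norm{\delta(h)}/N\le\Lambda\theta_i+2\eta$. Apply~\eqref{eq:approx} to
  $\mu$ and to the members of $H'$, and then use Lemma~\ref{lem:balance}.
  Since $1/N\le\eta\le\theta_i$, we obtain
  \begin{align*}
    \norm{\Delta_\Gamma(S^i(\mu))}
    &\le 2K_i\eta+\frac1N
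       \Bigl\lVert\delta(\mu)-\sum_{h\in H'}\delta(h)\Bigr\rVert\\
    &\le 2K_i\eta+c(K_i)\,(1/N+\Lambda\theta_i+2\eta)
     \le b(K_i)\theta_i. \qedhere
  \end{align*}
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flat}}\label{app:flat}
\begin{proof}
  We use the constants fixed in Section~\ref{sec:witnesses}. Let $\nu$ be
  a node of level $n$. If $|I(\nu)|\le\lambda_m$, then
  $|\Delta_x(I(\nu))|\le\Lambda\lambda_m\le\Lambda\eps'\le\eps$. So assume
  $|I(\nu)|>\lambda_m$. Take $\mu_j$ and $C_j$ from
  Lemma~\ref{lem:unwind}. For $1\le i\le m$, define
  \begin{align*}
    S^i_j&=S^i(\mu_j)\quad(0\le j\le n),\qquad S^i_{n+1}=\emptyset,\\
    R^i_j&=\bigcup\,\{I(h)\mid h\in C_j,\ |I(h)|>\lambda_i\}
      \quad(0\le j\le n+1).
  \end{align*}
  A node is at least as long as each of its descendants. Hence, for
  $0\le j\le n$, the three parts of Lemma~\ref{lem:unwind} imply the
  following, respectively.
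  \begin{enumerate}[label=(F\arabic*)]
  \item $R^i_j\subseteq R^i_{j+1}$, and $R^i_{j+1}\setminus R^i_j$ is the
    disjoint union of the sets $S^i(\mu)$ over all $\mu\in C_{j+1}$ that
    are longer than $\lambda_i$.
  \item $R^i_j=I(\nu)\setminus S^i_j$.
  \item $S^i_{j+1}\subseteq S^i_j$.
  \end{enumerate}

  Let $e_j=\Delta_x(R^m_{j+1})-\Delta_x(R^m_j)$. Since $R^m_0=\emptyset$
  and $R^m_{n+1}=I(\nu)$, we have
  \[ \Delta_x(I(\nu))=e_0+\cdots+e_n. \]
  By~(F2), the set $R^m_{j+1}\setminus R^m_j$ is included in
  $S^m_j\setminus S^m_{j+1}$. Together with (F1) and~(F3), this gives
  $|e_j|\le\Lambda\,(|S^m_j|-|S^m_{j+1}|)$. Therefore, the intervals
  \[ E_j=\bigl(\,|S^m_j|-|e_j|/\Lambda,\ |S^m_j|\,\bigr]
     \qquad(0\le j\le n) \]
  are pairwise disjoint. It remains to bound the measure of their union.

  Fix $j$. Since $m=4\kappa+1$, Lemma~\ref{lem:cuts}(i) provides an index
  $i=i(j)$ that is a gap of both $H(\mu_j)$ and $C_{j+1}$. By
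  Lemma~\ref{lem:sets}, $S^i_j$ is a $K_i$-set with
  \begin{equation}\label{eq:balanced}
    |\Delta_f(S^i_j)|\le b(K_i)\theta_i\le B(K_i)\theta_i.
  \end{equation}

  Next, we bound $e_j$. As $i$ is a gap of $C_{j+1}$, fewer than $K_i$
  nodes $\mu\in C_{j+1}$ are longer than $\lambda_i$. Each of them
  satisfies $H(\mu)\subseteq C_j\subseteq H(\mu_j)$, so $i$ is also a gap
  of $H(\mu)$. Thus, (F1) and Lemma~\ref{lem:sets} give
  \[ |\Delta_x(R^i_{j+1})-\Delta_x(R^i_j)|\le K_i\,b(K_i)\theta_i. \]
  Moreover, we have $R^i_j\subseteq R^m_j$, $R^i_{j+1}\subseteq R^m_{j+1}$
  and $S^m_j\subseteq S^i_j$. By Lemma~\ref{lem:cuts}(ii), applied to the
  cuts $C_j$, $C_{j+1}$ and $H(\mu_j)$, each of the three differences has
  measure at most $3\kappa\theta_i$. The first two yield
  \[ |e_j|/\Lambda\le(K_i\,b(K_i)+6\kappa)\,\theta_i. \]
  With the third and $B(K_i)=K_i\,b(K_i)+9\kappa$, we conclude that
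  \begin{equation}\label{eq:near}
    E_j\subseteq
    \bigl[\,|S^i_j|-B(K_i)\theta_i,\ |S^i_j|+B(K_i)\theta_i\,\bigr].
  \end{equation}

  Now fix $i$, and consider all $j$ with $i(j)=i$. By~(F3), their sets
  $S^i_j$ form a chain of $K_i$-sets, and these sets
  satisfy~\eqref{eq:balanced}. Since $f$ is
  $(K_i,B(K_i)\theta_i,\eps')$-thin, \eqref{eq:near} shows that the
  corresponding intervals $E_j$ have total length at most $\eps'$. Summing
  over the $m$ values of $i$, we obtain
  \[ |\Delta_x(I(\nu))|\le\sum_{j=0}^n|e_j|
     =\Lambda\sum_{j=0}^n|E_j|\le\Lambda m\eps'=\eps. \qedhere \]
\end{proof}

\end{document}
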